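\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}

\newcommand{\bC}{{\mathbb C}}
\newcommand{\bF}{{\mathbb F}}
\newcommand{\bK}{{\mathbb K}}
\newcommand{\bP}{{\mathbb P}}
\newcommand{\bQ}{{\mathbb Q}}
\newcommand{\bR}{{\mathbb R}}
\newcommand{\bZ}{{\mathbb Z}}
\newcommand{\cA}{{\mathcal A}}
\newcommand{\fH}{{\mathfrak H}}
\newcommand{\T}{\Theta}
\newcommand{\eps}{\varepsilon}
\newcommand{\Ker}{\operatorname{Ker}}
\newcommand{\Sp}{\operatorname{Sp}}
\newcommand{\SO}{\operatorname{SO}}

\theoremstyle{definition}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{theorem}[proposition]{Theorem}
\newtheorem{corollary}[proposition]{Corollary}
\numberwithin{equation}{section}

\begin{document}

\title[The integral monodromy of the primal cohomology]{The integral monodromy of the primal cohomology of theta divisors}
\author{Claude}
\date{Autonomous unpublished manuscript}

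\begin{abstract}
Let $\bK$ be the primal cohomology of a smooth theta divisor in a principally polarized abelian variety of dimension $g\geq 5$. We determine the vanishing cycles in $\bK$ and prove that the monodromy group has finite index in the group of isometries of $\bK$ commuting with $-1$. For odd $g$ we describe the monodromy group over Siegel space by congruence and orientation conditions. The simplicity theorem of Izadi and Wang for abelian fivefolds is a consequence.
\end{abstract}

\maketitle
\tableofcontents

\section*{Introduction}

Let $\T$ be a smooth symmetric theta divisor in a complex principally polarized abelian variety (ppav) $A$ of dimension $g$. By Poincar\'e duality, its primal cohomology can be written as
\[
\bK=\Ker\big(H_{g-1}(\T,\bZ)\longrightarrow H_{g-1}(A,\bZ)\big).
\]
It is a lattice of rank $g!-\frac1{g+1}\binom{2g}{g}$. Its intersection form $\langle\,,\rangle$ is nondegenerate and $\eps$-symmetric, where $\eps=(-1)^{g-1}$. We choose the sign of the form so that the Picard--Lefschetz formula reads $x\mapsto x-\langle x,v\rangle v$. Put $\rho=(-1)^g(-\mathrm{Id})_*$ and $\bK_\pm=\Ker(\rho\mp1)$.

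For $g=4$, Izadi and van Straten \cite{IvS} related $\bK$ to the cohomology of a cubic threefold, and Kr\"amer and Weissauer \cite{KW} computed the generic Mumford--Tate group. For $g=5$, Izadi and Wang \cite{IW} showed that $\bK_-$ has rank $6$ and consists of Hodge classes. Their main theorem is that $\bK_+$ (their $\bK^{-1}$), of rank $72$, is a simple Hodge structure when $A$ is very general. Conder, Dewey and Izadi \cite{CDI} constructed surfaces spanning the rank $6$ piece and computed their intersections. A related $E_6$ lattice was studied by Kr\"amer \cite{Kr}.

We study the monodromy of the whole lattice $\bK$, for all $g\geq5$. The ppav with singular theta divisor form the divisor $N_0=\theta_{null}\cup N_0'$ in $\cA_g$. Its inverse image in the Siegel space $\fH_g$ is $D=D'\cup\bigcup_m D_m$, where $D'$ lies over $N_0'$ and $D_m$ is the zero locus of the theta constant with even characteristic $m$. Let $\Gamma$ be the monodromy group of $\bK$ over the stack $\cA_g\setminus N_0$, let $\Gamma_0$ be the monodromy group over $\fH_g\setminus D$, and let $W$ be the subgroup generated by the loops around $D'$. Thus $W\subset\Gamma_0$ are normal subgroups of $\Gamma$.

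\begin{theorem}\label{thmarith}
For every $g\geq5$, the groups $W$, $\Gamma_0$ and $\Gamma$ have finite index in the group of isometries of $\bK$ commuting with $\rho$.
\end{theorem}

More precisely, we determine the vanishing cycles. Let $\Delta\subset\bK$ and $\Delta_m\subset\bK$ be the sets of vanishing cycles along $D'$ and $D_m$. Put
\[
\Lambda=\bZ[\rho]/(\rho^2-1),\qquad h(x,y)=\langle x,y\rangle+\langle x,\rho y\rangle\rho\in\Lambda ,
\]
and write $a_\pm$ for the values of $a\in\Lambda$ at $\rho=\pm1$. The $\Lambda$-bilinear form $h$ has a quadratic refinement $q:\bK\to\Lambda/(1-\eps)\Lambda$. For odd $g$ it is $q(x)=\frac12h(x,x)$. For even $g$ it is defined topologically in Lemma \ref{lemq}.

\begin{theorem}\label{thmcycles}
Let $g\geq5$, and fix one $\gamma_m\in\Delta_m$ for each $m$.
\begin{enumerate}
\item $\Delta=\{\delta\in\bK:\ q(\delta)=1,\ h(\delta,\bK)=\Lambda\}$.
\item $\Delta_m$ consists of the classes $\gamma=\gamma_m+x+\rho x$, $x\in\bK$, such that $\langle\gamma,\bK\rangle=\bZ$ and $q(x)_++\langle\gamma_m,x\rangle=0$ in $\bZ/(1-\eps)\bZ$.
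\end{enumerate}
\end{theorem}

This determines $W$ and $\Gamma_0$, which are generated by the corresponding Picard--Lefschetz transformations. For odd $g$ there is also a membership criterion. Call an isometry commuting with $\rho$ \emph{oriented} if it preserves the orientation of the maximal negative definite subspaces in both $\bK_+\otimes\bR$ and $\bK_-\otimes\bR$.

\begin{theorem}\label{thmodd}
For odd $g\geq5$, the group $\Gamma_0$ consists of all oriented isometries of the form
\[
x\longmapsto x+\sum_i h(x,a_i)b_i+\sum_m c_m\langle x,\gamma_m\rangle\gamma_m,\qquad a_i,b_i\in\bK,\quad c_m\in\bZ .
\]
The subgroup $W$ consists of those that can be written with all $c_m=0$.
\end{theorem}

We do not obtain such a criterion for even $g$, and we do not compute the finite quotient $\Gamma/\Gamma_0$ of $\Sp_{2g}(\bZ)$. The main theorem of \cite{IW} is contained in the following consequence of Theorem \ref{thmarith}.

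\begin{corollary}\label{corhodge}
For a very general ppav, the Hodge group of $\bK_\bQ$ is $\SO(\bK_+)$ if $g=5$, is $\SO(\bK_+)\times\SO(\bK_-)$ if $g\geq7$ is odd, and is $\Sp(\bK_+)\times\Sp(\bK_-)$ if $g\geq6$ is even.
\end{corollary}

Our model is Beauville's computation of the monodromy of projective hypersurfaces \cite{Bea86}. It applies the theorems of Ebeling \cite{Eb} and Janssen \cite{Ja} on vanishing lattices to the singularities $U_{12}$ and $E_6$. Two difficulties arise here. A theta divisor does not move in a linear system, so Lefschetz pencils are unavailable and singularities cannot be prescribed freely. Moreover, the nodes along $D'$ come in pairs, so the lattice theory has to be done over $\Lambda$.

In Section \ref{secvan} we prove that the vanishing cycles generate $\bK$, using products of elliptic curves, and that $D'$ is irreducible, using Jacobians. In Section \ref{seclim} we construct configurations of vanishing cycles from intermediate Jacobians of cubic threefolds. Section \ref{secquad} contains the algebra over $\Lambda$. The theorems are proved in Section \ref{secglobal}. We assume $g\geq5$ throughout.

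\section{Vanishing cycles along $N_0$}\label{secvan}

\subsection{The local monodromy}
We use the following theorem of Debarre (\cite{De} with its erratum; see also \cite{GS,FGSV}). The divisors $\theta_{null}$ and $N_0'$ are irreducible. At a general point of $\theta_{null}$ the singular locus of $\T$ is one node, fixed by $-\mathrm{Id}$. At a general point of $N_0'$ it consists of two nodes exchanged by $-\mathrm{Id}$.

By the heat equation, the critical value of the theta function near a node has nonzero differential on $\fH_g$. The monodromies around $D'$ and $D_m$ are therefore
\[
T_\delta x=x-h(x,\delta)\delta\quad(\delta\in\Delta),\qquad
S_\gamma x=x-\langle x,\gamma\rangle\gamma\quad(\gamma\in\Delta_m).
\]
They generate $\Gamma_0$ because $\fH_g$ is simply connected. The set $\Delta$ is stable under the units $\pm1,\pm\rho$ of $\Lambda$. Since $\delta$ and $\rho\delta$ are represented by disjoint spheres, $h(\delta,\delta)=1+\eps$. Put $\Delta_{null}=\bigcup_m\Delta_m$.

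\begin{lemma}\label{lemeven}
For $\gamma,\gamma'\in\Delta_{null}$ we have $\rho\gamma=\gamma$, and $\langle\gamma,\gamma'\rangle$ is even.
\end{lemma}
\begin{proof}
Parallel transport can be made equivariant. So both classes are represented by spheres $S^{g-1}$ on which $-\mathrm{Id}$ is the antipodal map, of degree $(-1)^g$. Make their images transverse in the smooth part of $\T/\pm1$. The intersection points in $\T$ then come in pairs.
\end{proof}

\subsection{Generation}

\begin{proposition}\label{propgen}
The group $\bK$ is generated by $\Delta\cup\Delta_{null}$.
\end{proposition}
\begin{proof}
Since $\bK$ is a direct summand of $H_{g-1}(\T,\bZ)$, it suffices to show, for each prime $p$, that a class $x\in H^{g-1}(\T,\bF_p)$ which kills all vanishing cycles comes from $A$. We use coefficients in $\bF_p$.

Let $\pi_A$, $\pi_\T$ and $\pi$ be the families over $\fH_g$ with fibers $A$, $\T$ and $A\setminus\T$. With $\mathcal G=R^g\pi_!\bF_p$, we have the exact sequence
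\[
R^{g-1}\pi_{A*}\bF_p\longrightarrow R^{g-1}\pi_{\T*}\bF_p\longrightarrow\mathcal G\longrightarrow R^g\pi_{A*}\bF_p .
\]
The class $x$ is $\Gamma_0$-invariant. Up to homotopy, a nodal fiber is obtained from a nearby fiber by attaching $g$-cells along the vanishing cycles. Hence $x$ defines a section of $R^{g-1}\pi_{\T*}\bF_p$ outside a closed analytic subset $i:Z\hookrightarrow\fH_g$ of codimension at least $2$. Let $s$ be its image in $\mathcal G$.

The map $\pi$ is pulled back from a smooth affine morphism over a moduli space with level structure. By Artin's theorem \cite[4.1.2]{BBD}, $R\pi_!\bF_p[g+\dim\fH_g]$ lies in ${}^pD^{\geq0}$. So $R\pi_!\bF_p$ is concentrated in degrees $\geq g$, and $i^!R\pi_!\bF_p$ in degrees $\geq g+2$. It follows that $s$ extends to $\fH_g$. Its image in the local system $R^g\pi_{A*}\bF_p$ is zero.

At a product $A=E_1\times\dots\times E_g$ of elliptic curves, the stalk of $\mathcal G$ is
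\[
H^g_c\Big(\prod(E_i\setminus\{pt\})\Big)=\bigotimes H^1(E_i),
\]
which injects into $H^g(A)$. Thus $s$ vanishes near this point, and hence on the connected set $\fH_g\setminus D$. So $x$ comes from $A$.
\end{proof}

\subsection{Irreducibility in Siegel space}

\begin{proposition}\label{propirr}
The divisor $D'$ is irreducible. Hence $\Gamma_0$ acts transitively on $\Delta/\{\pm1,\pm\rho\}$.
\end{proposition}
\begin{proof}
The group $\Sp_{2g}(\bZ)$ permutes the components of $D'$ transitively, so it suffices to find an invariant one. Let $\mathcal S$ be the locus $\theta=\partial_1\theta=\dots=\partial_g\theta=0$ in the universal abelian variety over $\fH_g$.

For a general curve $C$, the singular locus $W^1_{g-1}(C)$ of the theta divisor is irreducible of dimension $g-4$. Its general point $L$ is a double point whose tangent cone $Q_L$ has rank $4$, with rulings cutting out $|L|$ and $|K_C-L|$ \cite[Chapters V, VI]{ACGH}. Thus $L\mapsto[Q_L]$ is generically finite. At a general $L$ it is an immersion, and the kernel of $Q_L$ is the tangent space to $W^1_{g-1}(C)$.

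At such a point $\mathcal S$ is smooth of codimension $g+1$. Indeed, suppose that $a\,d\theta+d(\partial_v\theta)=0$. The components along the fiber say that $v\in\Ker Q_L$. By the heat equation, the components along $\fH_g$ say that $aQ_L+\partial_vQ_L=0$. The immersion property gives $v=0$, and then $a=0$.

As $C$ varies over the inverse image in Teichm\"uller space of a small Zariski open subset of $\mathcal M_g$, these points form a connected $\Sp_{2g}(\bZ)$-invariant set. They therefore lie on a single, invariant, component of $\mathcal S$, of dimension $\dim\fH_g-1$. Let $Z$ be its image in $\fH_g$, and let $k\leq g-4$ be the dimension of $\operatorname{Sing}\T$ at a general point of $Z$. Then $\operatorname{codim}Z\leq k+1$. By \cite[Theorem 2.1]{CvdG}, for $1\leq k\leq g-3$ the ppav with $\dim\operatorname{Sing}\T=k$ have codimension at least $k+2$. So $k=0$ and $Z$ is a component of $D$. It lies in $D'$ because a general curve has no vanishing theta constant.
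\end{proof}

\section{Degenerations near products and cubic threefolds}\label{seclim}

\subsection{A limit of theta functions}
Write $g=g_1+g_2$ with $g_2\geq0$. Let $\theta_1(\tau_1,z)$ be a theta function with half-integer characteristic, of genus $g_1$. Assume that its expansion at $z=0$ starts with a form $f$ of degree $r\in\{2,3\}$ defining a smooth projective hypersurface. Let $v$ be one of a system of linear coordinates; if $g_2>0$, assume $\partial_v^3f=0$. Let $\theta_2(w)$ be the Riemann theta function of some $\tau_2\in\fH_{g_2}$, with $\theta_2(0)\neq0$, and let $d\in\bC^{g_2}$. For a form $\ell$ of degree $r-2$ put
\[
\phi=(2\pi i)^{-2}\partial_d^2\log\theta_2,\qquad
\Phi_\ell(y,w)=f(y)+\ell(y)+\tfrac12\phi(w)\,\partial_v^2f(y).
\]
Let $\theta$ be the theta function of genus $g$ with the product characteristic.

\begin{lemma}\label{lemlimit}
For small $s\neq0$ there are period matrices $\tau_s(\ell)$, affine in $\ell$, and odd open embeddings $j_s$ into $\bC^g$, such that
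\[
\lim_{s\to0}\ s^{-r}\,\theta\big(\tau_s(\ell),j_s(y,w)\big)/\theta_2(w)=\Phi_\ell(y,w),
\]
uniformly for bounded $\ell,y$ and small $w$.
\end{lemma}
\begin{proof}
By the heat equation, $s^{-r}\theta_1(\tau_1+s^2\sigma,sy)$ tends to $f+\frac1{4\pi i}\sum\sigma_{jk}\partial_j\partial_kf$. Since $f$ is not a cone, we can choose $\sigma$, linearly in $\ell$, so that this limit is $f+\ell$. For $n\in\bZ^{g_2}$ let $p_n(w)$ be the $n$-th term of the series $\theta_2(w)$, divided by $\theta_2(w)$. Put $\mu(w)=\sum p_n(w)\,d\cdot n$, an odd function. Then
\[
\sum p_n=1,\qquad\sum p_n\,(d\cdot n-\mu)=0,\qquad\sum p_n\,(d\cdot n-\mu)^2=\phi .
\]
Let $\mathbf v$ be the vector corresponding to $\partial_v$, and set
\[
\tau_s(\ell)=\begin{pmatrix}\tau_1+s^2\sigma&s\,\mathbf v\,d^t\\ s\,d\,\mathbf v^t&\tau_2\end{pmatrix},\qquad j_s(y,w)=\big(s(y-\mu(w)\mathbf v),w\big).
\]
Summing the theta series over $\bZ^{g_1}$ first, the function in the statement becomes
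\[
\sum_np_n(w)\,s^{-r}\theta_1\big(\tau_1+s^2\sigma,\ s(y+(d\cdot n-\mu)\mathbf v)\big).
\]
This is holomorphic in $s$. Its value at $s=0$ is $\sum p_n\,(f+\ell)(y+(d\cdot n-\mu)\mathbf v)=\Phi_\ell$.
\end{proof}

The image of $j_s$ lies in a small ball around $0$. This ball embeds in the abelian variety and contains no other fixed point of $-\mathrm{Id}$.

\begin{lemma}\label{lemtransfer}
Suppose that, for $\ell=\ell_0-t\ell_1$, the equation $\Phi_\ell=0$ reads $F=t$ near a point $p=(y_0,0)$, where $F$ has an isolated critical point. Then there is a homomorphism from the Milnor lattice of $F$ to $\bK$ which preserves $\langle\,,\rangle$ and has the following properties.
\begin{enumerate}
\item If $p=0$, it sends one element of a distinguished basis to $\Delta_{null}$ and the others to $\Delta$.
\item If $p\neq0$, it sends all vanishing cycles of $F$ to $\Delta$, and $h=\langle\,,\rangle$ on its image.
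\end{enumerate}
\end{lemma}
\begin{proof}
Fix a Milnor ball $B$ around $p$ and a small $s$. A small general translate of the disk $t\mapsto\tau_s(\ell_0-t\ell_1)$ meets $D$ transversely at general points. By Lemma \ref{lemlimit} and the implicit function theorem, its theta divisors cut out on $B$ the level sets of a function $F'$ close to $F$. Their singularities are nodes, so $F'$ is a Morsification of $F$, and its critical points give a distinguished basis.

If $p=0$, then $F'$ is even, and $0$ is its only critical point fixed by $-\mathrm{Id}$. This gives (1). If $p\neq0$, take $B$ disjoint from $-B$. Then the basis maps into $\Delta$, and the image is orthogonal to its transform by $\rho$. So the $T_\delta$ attached to the basis act on the image as the Picard--Lefschetz transformations of $F$. This gives (2).
\end{proof}

If $\tau_2$ is block diagonal, $\phi$ is the sum of the functions attached to the blocks. We use two kinds of blocks.

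\begin{lemma}\label{lemblocks}
If $g_2=1$ and $d\neq0$, then $\phi$ has a nondegenerate critical point at $0$. If $g_2=2$, one can choose $\tau_2$ and $d$ so that $\phi$ has a critical point of type $A_k$ at $0$, with $3\leq k<\infty$.
\end{lemma}
\begin{proof}
In the first case $\phi$ is an even elliptic function of degree $2$. In the second, take a principally polarized surface $(B,\Xi)$ of Picard number one. The Hessian determinant of the even function $\phi$ at $0$ is a binary quartic in $d$, so it vanishes for some $d\neq0$. The section $\sigma=\theta_2^2\,(\phi-\phi(0))$ of $\mathcal O_B(2\Xi)$ restricts on $\Xi$ to a nonzero multiple of $(\partial_d\theta_2)^2\neq0$.

Suppose the critical point is not isolated. Then $\operatorname{div}\sigma$ is nonreduced, hence equal to $2\Xi'$ for a translate $\Xi'\neq\Xi$. But $\Xi'|_\Xi=\operatorname{div}(\partial_d\theta_2)$ belongs to $|\mathcal O_\Xi(\Xi)|$. This contradicts the injectivity of $\operatorname{Pic}^0B\to\operatorname{Pic}^0\Xi$.

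The system $|2\Xi|$ embeds $B/\pm1$ in $\bP^3$, with a three-dimensional tangent space at the image of $0$. So $\sigma$ cannot vanish to order $4$ at $0$, and the Hessian has rank one. The singularity is thus of type $A_k$, and $k\geq3$ because $\phi$ is even.
\end{proof}

\begin{proposition}\label{proplink}
For every $\gamma\in\Delta_{null}$ there is $\delta\in\Delta$ with $\langle\delta,\gamma\rangle=1$, and for every $\delta\in\Delta$ there is such a $\gamma$. The set $\Delta$ generates $\bK$.
\end{proposition}
\begin{proof}
Let $\theta_1$ be the product of two odd theta functions of genus one, so that $f=u^2+v^2$ in suitable coordinates. Let $\tau_2$ consist of the surface of Lemma \ref{lemblocks} and $g-4$ elliptic curves. Then $F=u^2+v^2+\phi(w)$ has type $A_k$ at $0$. Every distinguished basis of $A_k$ has a connected diagram, with intersection numbers $0,\pm1$ between distinct elements. So Lemma \ref{lemtransfer}(1) gives one pair with $\langle\delta,\gamma\rangle=1$.

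The group $\Gamma$ is transitive on $\Delta_{null}/\pm1$ and on $\Delta/\{\pm1,\pm\rho\}$, which proves the first assertion. Since $\gamma=\delta-S_\gamma\delta$, the second follows from Proposition \ref{propgen}.
\end{proof}

\subsection{The quadratic form}
Let $R$ be $\bZ$ or $\Lambda$. A \emph{quadratic module} is a finitely generated $R$-module with an $\eps$-symmetric $R$-bilinear form $h$, possibly degenerate, and a map $q$ to $R/(1-\eps)R$ such that
\[
q(x+y)=q(x)+q(y)+h(x,y),\quad q(ax)=a^2q(x),\quad h(x,x)=(1+\eps)q(x).
\]

\begin{lemma}\label{lemq}
There is a unique $q$ that makes $(\bK,h)$ a quadratic module and equals $1$ on $\Delta$. It equals $1+\rho$ on $\Delta_{null}$.
\end{lemma}
\begin{proof}
As $\Delta$ is $\rho$-stable and generates $\bK$, it suffices to construct $q$ satisfying the first identity and equal to $1$ on $\Delta$. The value on $\Delta_{null}$ then follows from $q(\delta-\gamma)=1$ for a pair as in Proposition \ref{proplink}. For odd $g$, take $q(x)=\frac12h(x,x)$. For even $g$ we define $q=q_0+q_1\rho$ as follows.

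The stable normal bundle of $\T$ is the restriction of $\mathcal O_A(\T)$. The Wu class of degree $g$ of this bundle on $A$ is a multiple of $[\T]^{g/2}$, which is zero modulo $2$. Brown's construction \cite{Br} therefore gives $\psi:H^{g-1}(\T,\bF_2)\to\bZ/4$ with $\psi(x+y)=\psi(x)+\psi(y)+2\langle x,y\rangle$. On classes supported in a framed piece of $\T$ inside a ball of $A$, it is twice the Kervaire form. The latter equals $1$ on the vanishing cycle of a node, being the Seifert form modulo $2$ \cite{Le}. So $\psi=2$ on $\Delta$, and we put $q_0=\psi/2$ on $\bK$.

The form $q_1$ is that of Browder and Livesay \cite{BL}. Let $\T^\circ\subset\T$ be the complement of the finitely many fixed points. For $x\in H^{g-1}(\T,\bF_2)=H_c^{g-1}(\T^\circ,\bF_2)$, pull back Steenrod's equivariant external square of $x$ by the proper equivariant map $z\mapsto(z,-z)$. This defines
\[
q_1(x)\in H_c^{2g-2}(\T^\circ/\pm1,\bF_2)=\bF_2 .
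\]
The external square is additive up to the transfer of $x\times y$, so $q_1(x+y)=q_1(x)+q_1(y)+\langle x,\rho y\rangle$. Finally, $q_1$ vanishes on $\Delta$, because the vanishing sphere is disjoint from its negative.
\end{proof}

For odd $g$, the lattices $L_\pm=\bK/\bK_\mp$ are quadratic modules over $\bZ$, with forms $h_\pm$ and $q_\pm$.

\subsection{Frames}
A \emph{frame} in a quadratic module is a set of six vectors
\[
\alpha,\quad\beta,\quad\alpha+e_1,\quad\alpha+f_1,\quad\alpha+e_2,\quad\alpha+f_2,
\]
all with $q=1$, such that $h(\alpha,\beta)=h(f_i,e_i)=1$ and the planes $R\alpha+R\beta$, $U_1=Re_1+Rf_1$, $U_2=Re_2+Rf_2$ are mutually orthogonal. Then $q(e_i)=q(f_i)=0$, so the $U_i$ are hyperbolic planes.

The vanishing cycles of $E_6$ in the skew-symmetric case, and of $U_{12}:x^3+y^3+z^4$ in the symmetric case, contain a frame (compare \cite{Bea86}). Indeed, the first Milnor lattice is unimodular of rank $6$ and Arf invariant $1$. The second contains the orthogonal sum of $A_2$ and two hyperbolic planes. In both, the vanishing cycles are all the vectors with $q=1$ that have product $1$ with some lattice vector \cite{Ja,Eb}.

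We also use that the theta divisor of the intermediate Jacobian of a smooth cubic threefold $\{f=0\}$ has a unique singular point, with tangent cone $\{f=0\}$ \cite{Bea82}. So Lemma \ref{lemlimit} applies to every such $f$, with $g_1=5$.

\begin{proposition}\label{propframe}
If $g\geq6$, then $\Delta$ contains a frame of $\bK$. If $g=5$, then $L_-\cong E_6$.
\end{proposition}
\begin{proof}
Take $f=x_1^3+x_2^3+x_3^3+u^3+uv^2$ and $\ell=2v-tu$. Where $u\neq0$, the equation $\Phi_\ell=0$ reads $F=t$ with
\[
F=\frac{x_1^3+x_2^3+x_3^3}{u}+\Big(v+\frac1u\Big)^2+u^2-\frac1{u^2}+\phi(w).
\]
Let $p\neq0$ be a point with $x=w=0$, $u^4=-1$, $v=-1/u$. Up to a constant, the germ of $F$ at $p$ is equivalent to $x_1^3+x_2^3+x_3^3+u^2+v^2+\phi(w)$.

First let $\tau_2$ be a product of elliptic curves. Since $x_2^3+x_3^3$ deforms to $A_3$, the germ deforms to $E_6$. For even $g$, Lemma \ref{lemtransfer}(2) gives a frame. For $g=5$ it gives an embedding $E_6\subset L_-$. This is an equality, because $L_-$ has rank $6$ \cite{IW} and $E_6$ has discriminant $3$.

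For odd $g\geq7$, let $\tau_2$ consist of the surface of Lemma \ref{lemblocks} and $g-7$ elliptic curves. The germ is then stably equivalent to $x_1^3+x_2^3+x_3^3+w^{k+1}$ with $k\geq3$. This deforms to $U_{12}$, and Lemma \ref{lemtransfer}(2) again gives a frame.
\end{proof}

\begin{proposition}\label{propframe5}
If $g=5$, the image of $\Delta$ contains a frame of $L_+$.
\end{proposition}
\begin{proof}
Take $g_2=0$ and a general cubic $f$. The hypersurface $Z_\ell=\{f+\ell=0\}\subset\bC^5$ is an affine part of the cubic fourfold $Y=\{f+y_0^2\ell=0\}$. The map $y\mapsto-y$ extends to an involution $\iota$ of $Y$. For smooth $Y$, let $T\subset H^4(Y,\bZ)$ be the anti-invariant lattice. Laza, Pearlstein and Zhang \cite{LPZ} prove that $T\cong U^2\oplus D_4^3$, where $U$ is the hyperbolic plane. They also prove that the period map embeds the moduli space of these fourfolds as a dense open subset of the quotient of the period domain by $O^+(T)$. So the monodromy group, as $f$ and $\ell$ vary, is $O^+(T)$ up to sign.

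When $\{\ell=0\}$ is simply tangent to $\{f=0\}$, the hypersurface $Z_\ell$ has two nodes exchanged by $\iota$. A vanishing cycle $c$ of one of them gives $t_c=c-\iota c\in T$, with $t_c^2=4$ and $t_c\cdot T\subset2\bZ$. The discriminants in the space of linear forms $\ell$ form a topologically locally trivial family over a Zariski open set of cubics. Hence the set of vectors $t_c$ obtained with our fixed $f$ is invariant under $O^+(T)$.

This group is transitive on the vectors $t$ with $t^2=4$ and $t\cdot T\subset2\bZ$. This follows from Eichler's criterion \cite[Proposition 3.3]{GHS}, the surjectivity of $O^+(T)\to O(T^\vee/T)$ \cite[3.6.3]{Ni}, and Witt's theorem over $\bF_2$. Therefore every vector of square $2$ in $T^\vee(2)$ is of the form $t_c/2$. The classification of indefinite even $2$-elementary lattices \cite[3.6.2]{Ni} gives
\[
T^\vee(2)\cong U(2)^2\oplus D_4^3\cong U^2\oplus D_4\oplus E_8(2).
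\]
Indeed, both have signature $(14,2)$, discriminant group $(\bZ/2)^{10}$ and integer-valued discriminant form. The last lattice contains a frame. Choose six vanishing paths, with a common origin, that realize it.

Along these paths all $Z_\ell$ are transverse to a fixed large sphere. By Lemma \ref{lemlimit}, their parts inside it are approximated by symmetric open subsets of theta divisors. The nodes persist along smooth hypersurfaces in the parameter space. After a small perturbation we thus get six paths in $\fH_g\setminus D$ ending at general points of $D'$, with the same vanishing cycles. For two of these cycles, $h(c,c')_+=c\cdot c'-c\cdot\iota c'=\frac12t_c\cdot t_{c'}$. This is the product of $t_c/2$ and $t_{c'}/2$ in $T^\vee(2)$.
\end{proof}

\section{General facts about quadratic modules}\label{secquad}

In this section $R$ is $\bZ$ or $\Lambda$, the sign $\eps$ is arbitrary, and $V$ is a quadratic module containing orthogonal hyperbolic planes $U_1,U_2$, with bases as above. We write $O(V)$ for the group of $R$-linear automorphisms preserving $h$ and $q$. Over $\bZ$ the methods go back to Eichler; see \cite{Kn,GHS}.

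\subsection{Eichler transformations}
For $u\in\{e_i,f_i\}$, $x\in U_i^\perp$ and a lift $c\in R$ of $q(x)$, define $E(u,x,c)\in O(V)$ by
\[
E(u,x,c)\,y=y+h(y,u)x-h(x,y)u-c\,h(y,u)u .
\]
We omit $c$ when its choice does not matter. Direct computation gives
\begin{align}
E(u,x,c)E(u,x',c')&=E(u,x+x',c+c'+h(x,x')),\label{eqadd}\\
T_\alpha^{-1}T_{\alpha+u}&=E(u,\eps\alpha,1)\qquad(\alpha\in U_i^\perp,\ q(\alpha)=1).\label{eqTT}
\end{align}
For a submodule $N\supset U_1\oplus U_2$, let $E(N)\subset O(V)$ be generated by all these transformations with $x\in N$. It preserves $N$ and acts trivially on $V/N$.

\begin{lemma}\label{lemeuclid}
Let $\lambda:N\to R$ be linear and surjective. Its $E(N)$-orbit contains a form vanishing on $U_2$, a form vanishing on $U_1$, and a form with value $1$ on $e_1$.
\end{lemma}
\begin{proof}
Put $a=\lambda(e_1)$, and let $b$ be either $\lambda(e_2)$ or $\lambda(f_2)$. For $s\in R$, the transformations $E(e_1,sf_2)$ and $E(e_1,se_2)$ add any multiple of $a$ to one of these two values, without changing $a$ or the other value. The transformations $E(f_1,se_2)$ and $E(f_1,sf_2)$ add any multiple of $b$ to $a$.

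Suppose $\lambda(U_2)=0$. Then a suitable $E(f_2,x)$ makes $\lambda(e_2)=1$, after which we can make $a=1$. By the symmetry of $U_1$ and $U_2$, it therefore suffices to achieve $\lambda(U_2)=0$. For this it is enough that $a$ divide both values $b$.

Let $R=\bZ$. If $\lambda(U_2)\neq0$, we can make $a\neq0$. Take $|a|>0$ minimal in the orbit. Euclidean division shows that $a\mid b$.

Let $R=\Lambda=\{(a_+,a_-)\in\bZ^2:a_+\equiv a_-\bmod2\}$. By the first case, applied to $N/(1+\rho)N$, we can make $a_-=1$. Subject to this, take the odd number $|a_+|$ minimal. If $a_+\nmid b_+$, we can make $0<|b_+|<|a_+|$. Then one of $a\pm(1+\rho)b$ contradicts minimality. So $a_+\mid b_+$, and $b/a=(b_+/a_+,b_-)$ lies in $\Lambda$.
\end{proof}

\begin{lemma}\label{lemeichler}
Let $\xi,\xi'\in V$ satisfy $\xi-\xi'\in N$, $q(\xi)=q(\xi')$ and $h(\xi,N)=h(\xi',N)=R$. Then $k\xi=\xi'$ for some $k\in E(N)$. If $h(\xi,e_1)=h(\xi',e_1)=1$, we can take $k$ fixing $e_1$.
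\end{lemma}
\begin{proof}
By Lemma \ref{lemeuclid} we may assume $\xi=f_1+ae_1+y$ and $\xi'=f_1+a'e_1+y'$, with $y,y'\in U_1^\perp$ and $y'-y\in N$. Applying $E(e_1,y'-y)$ to $\xi$, we may assume $y=y'$. Then $a-a'\in(1-\eps)R$, and $E(e_1,0,a-a')$ sends $\xi$ to $\xi'$.
\end{proof}

\subsection{Generating isometries}
Consider an endomorphism of the form
\begin{equation}\label{eqw}
wy=y+\sum_ih(y,a_i)b_i,\qquad a_i,b_i\in V .
\end{equation}
Choose lifts $c_i\in R$ of $q(b_i)$, and define its \emph{defect}
\[
\Omega=\sum_ib_i\otimes a_i+\sum_ic_i\,a_i\otimes a_i+\sum_{i<j}h(b_i,b_j)\,a_i\otimes a_j .
\]
Regard $a\otimes b$ as the bilinear form $(y,y')\mapsto h(y,a)h(y',b)$. Then
\begin{equation}\label{eqdefect}
\begin{aligned}
q(wy)-q(y)&=\Omega(y,y),\\
h(wy,wy')-h(y,y')&=\Omega(y,y')+\eps\,\Omega(y',y).
\end{aligned}
\end{equation}
We view $\Omega$ in $S(V)=(V\otimes_RV)/(x\otimes y-\eps\,y\otimes x)$.

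\begin{lemma}\label{lemdefect}
If $\Omega=0$ in $S(V)$, then $w\in E(V)\,O(U_2)$.
\end{lemma}
\begin{proof}
Choose a surjection $P=U_1\oplus U_2\oplus Rp_1\oplus\dots\oplus Rp_n\to V$ sending the $p_j$ into $(U_1\oplus U_2)^\perp$. Pull back $h$ and $q$, and lift the $a_i,b_i$ to $P$. The defect in $S(P)$ then has the form $\sum r_l\otimes z_l$, with $r_l$ in the kernel of $P\to V$. The $r_l$ are in the radical and have $q=0$. So appending the pairs $(a,b)=(z_l,-r_l)$ makes the defect zero, without changing the induced map on $V$.

Let $\widehat P=P\oplus\bigoplus R\xi_j$, where $h(\xi_j,p_k)=\delta_{jk}$, $q(\xi_j)=0$, and the $\xi_j$ are orthogonal to each other and to $U_1\oplus U_2$. This module is unimodular. By \eqref{eqdefect}, formula \eqref{eqw} defines $\widehat w\in O(\widehat P)$ with $(\widehat w-1)\widehat P\subset P$.

Let $P_j$ be spanned by $U_1,U_2,p_1,\dots,p_j$, and suppose $(\widehat w-1)\widehat P\subset P_j$ with $j\geq1$. Then $\widehat wP_j=P_j$, so Lemma \ref{lemeichler} applies to $\widehat w\xi_j$ and $\xi_j$ with $N=P_j$. Multiplying $\widehat w$ on the left by an element of $E(P_j)$, we make it fix $\xi_j$. Then $(\widehat w-1)\widehat P\subset P_j\cap\xi_j^\perp=P_{j-1}$.

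By descending induction we reach $\widehat w\in O(U_1\oplus U_2)$. Two more applications of Lemma \ref{lemeichler} make $\widehat w$ fix $e_1$ and $f_1$. All the transformations used descend to $E(V)$.
\end{proof}

\begin{proposition}\label{propgroup}
Assume that $V$ is torsion free over $\bZ$ and that $h$ is nondegenerate. Then $E(V)\,O(U_2)$ contains
\begin{enumerate}
\item a subgroup of finite index in the group of $R$-linear isometries of $h$;
\item every isometry of the form \eqref{eqw}, if $\eps=1$;
\item all of $O(V)$, if $R=\bZ$ and $h$ is unimodular.
\end{enumerate}
\end{proposition}
\begin{proof}
By \eqref{eqdefect}, the defect of an isometry of $h$ is a torsion element of $S(V)$.

(1) Let $n>0$ kill the torsion of $S(V)$. The maps $\sum h(\cdot,a_i)b_i$ have finite index in $\operatorname{End}_RV$. So every isometry congruent to $1$ modulo a suitable integer has an expression \eqref{eqw} with all $a_i\in nV$. Its defect is torsion and lies in $nS(V)$, hence is zero.

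(2) For $R=\bZ$ the group $S(V)$ is torsion free. For $R=\Lambda$, the module $V$ is a direct sum of copies of $\Lambda$ and of $\Lambda/(1\pm\rho)$. So the torsion of $S(V)$ is generated by the elements $y\otimes x$ with $\rho x=x$ and $\rho y=-y$. For such a pair, $h(\cdot,x)y=0$ and $q(y)x=0$. Appending $(a,b)=(x,y)$ thus leaves $w$ unchanged and adds to $\Omega$ the element
\[
\Big(y+\sum_ih(b_i,y)a_i\Big)\otimes x=w^{-1}y\otimes x .
\]
Repeating this, we can make $\Omega=0$.

(3) Every $w\in O(V)$ has the form \eqref{eqw}, so by (2) we may assume $\eps=-1$. By \eqref{eqdefect}, the matrix of $\Omega$ is symmetric with even diagonal. Hence $\Omega=0$ in $S(V)$.
\end{proof}

\section{The global monodromy group}\label{secglobal}

\subsection{The monodromy around $N_0'$}
Put $(R,V)=(\Lambda,\bK)$ if $g\geq6$, and $(R,V)=(\bZ,L_+)$ if $g=5$. In the next proposition, $\Delta$, $W$ and $\Gamma_0$ denote their images in $V$ and $O(V)$. Fix a frame in $\Delta$, using Proposition \ref{propframe} or \ref{propframe5}. The idea of enlarging a submodule that contains two hyperbolic planes comes from \cite{Eb,Ja}.

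\begin{proposition}\label{propmain}
We have $E(V)\subset W$ and $\Delta=\{\delta\in V:q(\delta)=1,\ h(\delta,V)=R\}$.
\end{proposition}
\begin{proof}
For $u\in\{e_i,f_i\}$, let $M_u$ be the set of $x\in U_i^\perp$ such that $E(u,x,c)\in W$ for some $c$. It is a group by \eqref{eqadd}. Since $W$ is normal, $M_u$ is stable under the elements of $\Gamma_0$ fixing $U_i$ pointwise. In particular,
\begin{equation}\label{eqM}
x\in M_u,\quad\delta\in\Delta\cap U_i^\perp\quad\Longrightarrow\quad h(x,\delta)\delta\in M_u .
\end{equation}

\smallskip\noindent{\bf (1) The span of the frame.}
By \eqref{eqTT}, $\alpha\in M_u$. By \eqref{eqM}, $M_u$ then contains $\beta$, $e_j$ and $f_j$, where $j=3-i$. The commutator of $E(u,\alpha)$ and $E(u,\beta)$ is $E(u,0,\pm(1-\eps))$. So $W$ contains the Eichler transformations with integral data in the $\bZ$-span of $e_1,f_1,e_2,f_2$. Applying Lemma \ref{lemeuclid} over $\bZ$ to this span, we can move any $\gamma\in\Delta_{null}$ into $U_i^\perp$ by these transformations. They fix $\alpha$.

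By Proposition \ref{proplink}, there is thus $\gamma\in\Delta_{null}$ orthogonal to $U_i$ with $\langle\alpha,\gamma\rangle=1$. Then $\gamma=\alpha-S_\gamma\alpha\in M_u$. If $R=\Lambda$, \eqref{eqM} gives $(1+\rho)\alpha\in M_u$, so $\rho\alpha\in M_u$. Using \eqref{eqM} again, $M_u$ contains the $R$-span of $\alpha,\beta,e_j,f_j$. Commutators now give every $E(u,0,c)$, so the choice of $c$ is irrelevant.

Put $M=\{x:Rx\subset M_{e_1}\}$ and $N=U_1\oplus M$. The group $E(U_1\oplus U_2)\subset W$ fixes $(U_1\oplus U_2)^\perp$, and by Lemma \ref{lemeichler} it carries $e_1$ to each $u$. Hence $E(N)\subset W$. We will show that $N=V$.

\smallskip\noindent{\bf (2) The vanishing cycles in $N$.}
Let $C=\{\delta\in\Delta:h(\delta,N)=R\}$. By Lemma \ref{lemeuclid}, $E(N)$ moves any $\delta\in C$ into $U_1^\perp$, without changing it modulo $N$. Then $h(M,\delta)=R$, and \eqref{eqM} gives $\delta\in M$. So $C\subset N$. Since $\alpha\in C$, Lemma \ref{lemeichler} shows that
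\[
C=\{\delta\in N:q(\delta)=1,\ h(\delta,N)=R\}
\]
and that $C$ is a single $E(N)$-orbit.

Call $\delta,\delta'$ \emph{neighbors} if $h(\delta,\delta')$ is a unit. A neighbor in $\Delta$ of an element of $C$ lies in $C$. Moreover, each $\delta\in C$ spans $N$ together with its neighbors. To see this we may take $\delta=e_1+f_1$. Its neighbors include all $e_1+x$ with $x\in M$ and $q(x)=1$. It suffices to let $x$ run through $\alpha$, $\alpha+e_2$, $\alpha+f_2$ and the vectors $y+e_2+cf_2$, where $y\in M\cap U_2^\perp$ and $c$ lifts $1-q(y)$.

\smallskip\noindent{\bf (3) The module $N$ is $\Gamma_0$-invariant.}
By (1), each $S_\gamma$ is conjugate under $E(N)$ to a transformation fixing $U_1$. So it preserves $N$.

Now let $v\in\Delta$. Put $s=1+h(\alpha,v)h(v,e_1)$ and $\delta=\alpha+sf_1\in C$, and write $T_v\delta=\delta-cv$ with $c=h(\alpha,v)+s\,h(f_1,v)$. Suppose that $h(T_v\delta,N)$ lies in a maximal ideal $\mathfrak p$. Pairing with $\beta$ gives $c\notin\mathfrak p$. Pairing with $f_1$ then gives $h(v,f_1)\in\mathfrak p$, so $c\equiv h(\alpha,v)$. Pairing with $e_1$ gives
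\[
0\equiv s-h(\alpha,v)h(v,e_1)=1\pmod{\mathfrak p},
\]
which is absurd. So $T_v\delta\in C$. By (2), $T_v$ maps the neighbors of $\delta$ into $C$, and hence $N$ into $N$. As $T_v^{-1}$ is $T_v$ or $2-T_v$, we get $T_vN=N$.

\smallskip
By Proposition \ref{propirr}, the invariant set $C$ is now all of $\Delta$. By Proposition \ref{proplink}, $N=V$.
\end{proof}

\subsection{The divisors $D_m$}
The irreducibility of $\theta_{null}$ in $\cA_g$ is due to Freitag (see \cite{De}). We need the corresponding statement in Siegel space.

\begin{lemma}\label{lemDm}
Each $D_m$ is irreducible.
\end{lemma}
\begin{proof}
We may take $m$ to be the product of two odd and $g-2$ even characteristics of genus one. It makes $H=H_1(A,\bZ)$ a unimodular quadratic module with $\eps=-1$, which is the orthogonal sum of two planes $H',H''$ and $g-2$ hyperbolic planes. The stabilizer of $m$ is $O(H)$. It permutes the components of $D_m$ transitively, since $\theta_{null}$ is irreducible and only one even theta constant vanishes at its general point.

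At a diagonal period matrix, $\theta_m$ has a double point at $z=0$. By the heat equation $D_m$ is smooth there. So a single component $Z$ contains the diagonal matrices. Splitting off $H'$ or $H''$ gives two copies of $\fH_1\times\fH_{g-1}$ in $D_m$, and $Z$ is the only component containing either of them. Hence $Z$ is invariant under $O(H'^\perp)$ and $O(H''^\perp)$. These groups generate $O(H)$, by \eqref{eqadd} and Proposition \ref{propgroup}(3).
\end{proof}

\subsection{Proof of Theorem \ref{thmcycles}}
For $g\geq6$, part (1) is Proposition \ref{propmain}. Let $g=5$. The $E_6$ configuration of Proposition \ref{propframe} contains two elements of $\Delta$ with $h=\pm1$. By transitivity, every element of $\Delta$ satisfies the conditions in (1). Conversely, let $\delta$ satisfy them. By Proposition \ref{propmain}, $\delta-\delta'\in\bK_-$ for some $\delta'\in\Delta$. Since $h_-(\bK_-,\bK)\subset2\bZ$ and $L_-\cong E_6$ has odd discriminant,
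\begin{equation}\label{eqE6}
\text{the image of $\bK_-$ in $L_-$ lies in $2L_-$.}
\end{equation}
Two roots of $E_6$ that are congruent modulo $2$ agree up to sign. So $\delta=\delta'$ or $\delta=\rho\delta'$.

For (2), let $X_m$ be the set in the statement. Let $V_+$ be $L_+$ for odd $g$ and $\bK/(1-\rho)\bK$ for even $g$, with the forms $h_+,q_+$. Extend these to $V_+\oplus\bZ\xi$ by $q_+(\xi)=0$ and $h_+(\xi,x)=\langle\gamma_m,x\rangle$. Define $j:V_+\oplus\bZ\xi\to\bK_+$ by $j(\xi)=\gamma_m$ and $j(x)=x+\rho x$. Then $h_+(\eta,x)=\langle j\eta,x\rangle$ for all $\eta$ and all $x\in V_+$. Consequently $j$ intertwines the formulas for the $T_\delta$ and for the Eichler transformations, and
\[
X_m=j\big(\{\eta\in\xi+V_+:\ q_+(\eta)=0,\ h_+(\eta,V_+)=\bZ\}\big).
\]
The set in braces contains $\xi$ by Proposition \ref{proplink}. It is stable under the $T_\delta$, and it is one $E(V_+)$-orbit by Lemma \ref{lemeichler}. By Proposition \ref{propmain}, $X_m=W\gamma_m$.

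Let $\gamma\in\Delta_{null}$, and write $\langle\gamma_m,\gamma\rangle=2k$ using Lemma \ref{lemeven}. Then $S_\gamma\gamma_m=\gamma_m+x+\rho x$ with $x=-k\gamma$. By Lemma \ref{lemq}, $q(x)_++\langle\gamma_m,x\rangle=2k^2-2k^2=0$, so $S_\gamma\gamma_m\in X_m$. As $W$ is normal, $X_m=\Gamma_0\gamma_m$. Taking $x=-\gamma_m$ shows that $-\gamma_m\in X_m$. By Lemma \ref{lemDm}, $X_m=\Delta_m$. \qed

\subsection{Proof of Theorem \ref{thmodd}}
The $T_\delta$ and $S_\gamma$ act on $\bK_\pm$ trivially or as reflections in vectors of positive square. So they are oriented. Let $\mathfrak a$ be the additive group of the maps $\sum h(\cdot,a_i)b_i$. It is closed under composition, so $W\subset1+\mathfrak a$.

Conversely, let $w\in1+\mathfrak a$ be an oriented isometry. By Propositions \ref{propgroup}(2) and \ref{propmain}, after multiplying by an element of $W$ we may assume that $w$ acts on $V$ through $O(U_2)$. This group is generated by $T_{e_2+f_2}\in W$ and by the units of $R$. So we may assume that $w$ is multiplication by a unit on $U_2$. Since $-1$ on a hyperbolic plane reverses the orientation of a negative line, this unit is $1$. For $g\geq7$ this gives $w=1$. For $g=5$ it gives $(w-1)\bK\subset\bK_-$. By \eqref{eqE6}, $w$ then sends each root of $L_-\cong E_6$ to itself up to sign, so $w=\pm1$ on $L_-$. As $w\in1+\mathfrak a$ acts trivially on $L_-^\vee/L_-\cong\bZ/3$, again $w=1$. This proves the description of $W$.

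Put $p_\gamma=\langle\cdot,\gamma\rangle\gamma$ for $\gamma\in\Delta_{null}$. Composition with $p_\gamma$ on either side preserves $\mathfrak a$. Also $p_\gamma p_{\gamma'}\in\mathfrak a$, by Lemma \ref{lemeven} and the identity $2\langle\cdot,\gamma'\rangle\gamma=h(\cdot,\gamma')\gamma$. Finally, for $\gamma=\gamma_m+x+\rho x$ we have
\[
p_\gamma-p_{\gamma_m}=h(\cdot,x)\gamma+h(\cdot,\gamma_m)x\in\mathfrak a .
\]
By Theorem \ref{thmcycles}(2), every element of $\Gamma_0$ therefore has the stated form. Conversely, if an oriented isometry $w$ has that form, then $w\prod_mS_{\gamma_m}^{c_m}$ is oriented and lies in $1+\mathfrak a$. So it belongs to $W$. \qed

\subsection{Proof of Theorem \ref{thmarith}}
For odd $g$ this follows from Theorem \ref{thmodd}, because $\mathfrak a$ has finite index in $\operatorname{End}_\Lambda\bK$.

Let $g$ be even. By Theorem \ref{thmcycles}(1), $W$ is normal in $O(\bK)$. By Propositions \ref{propgroup}(1) and \ref{propmain}, it suffices to show that $O(U_2)$ has finite image in $O(\bK)/W$. An element of $O(U_2)$ is a pair $(o_+,o_-)$ of matrices in $\operatorname{SL}_2(\bZ)$. The matrix $o_+$ lies in the theta group, which is generated by $T_{e_2+f_2}$ and $E(e_2,0,2)$. Both belong to $W$, so we may assume $o_+=1$. The element is then $1+(1-\rho)X$ for an integral matrix $X$. Since it preserves $q$, the off-diagonal entries of $X$ are even. Hence $o_-=1+2X\equiv\pm1\bmod4$.

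The principal congruence subgroup of level $4$ has genus zero and six cusps. It is therefore generated by six fourth powers of primitive transvections, whose product is $1$. Under the theta group, four of them are conjugate to the one along $e_2$. The corresponding element of $O(U_2)$ is $E(e_2,0,2-2\rho)\in W$. The other two are conjugate to the one along $e_2+f_2$, so they have the same image modulo $W$. By the product relation, this image has order at most $2$. Thus the image of $O(U_2)$ has order at most $4$. \qed

\subsection{Proof of Corollary \ref{corhodge}}
Let $G$ be the group in the statement. It contains the Hodge group, which is connected, preserves $\langle\,,\rangle$, commutes with $\rho$, and for $g=5$ fixes $\bK_-$. The existence of a frame shows that $G$ is semisimple without compact factors. By Theorem \ref{thmarith} and Borel's density theorem, $G$ is the identity component of the Zariski closure of $\Gamma$. At a very general point, this component is contained in the Hodge group \cite{An}. \qed

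\end{document}
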